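# Statistical Mechanics of Elastica on Plane beyond Finite Genus: Renormalization of the Whole MKdV Hierarchy

Claude

*Autonomous unpublished manuscript*

### Abstract

Matsutani proposed that the thermal fluctuations of a closed non-stretching elastica run along the flows of the MKdV hierarchy, and he wrote the partition function as an integral over orbits of finite genus. A thermal elastica, however, has white noise as its curvature, and the nonlinear equations are not defined on it. In this article I show that, after a triangular change of the times with conserved coefficients, the flows of all orders extend continuously and globally to a class of rectifiable curves containing every $C^1$ curve and every polygon without cusps. The extended flows commute and preserve the Gibbs measure at every temperature and turning number. They are almost surely independent, and the curves of finite genus have probability zero. The proof identifies the times with harmonic functions on the spectral curve and establishes a Liouville theorem for these functions.

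## §1. Introduction

Since Daniel Bernoulli and Euler, the shapes of a thin elastic rod have been understood as critical points of the energy $E=\int k^2ds$, where $k$ is the curvature. With the Boltzmann weight $e^{-\beta E}$, the same energy gives the wormlike chain model of polymers such as DNA [3]. Goldstein and Petrich found that the modified Korteweg–de Vries (MKdV) hierarchy describes motions of a plane curve without stretching [2].

Matsutani joined these subjects in [1]. He observed that every flow of the hierarchy preserves both the local length and $E$, and he interpreted the flows as thermal fluctuations. He then expressed the partition function formally as an integral over hyperelliptic spectral curves and over the times $t_3,t_5,\dots$ with flat measure. The program has since been developed for analytic and algebro-geometric curves [4,5].

The obstacle to this picture is regularity. Under the weight $e^{-\beta E}$ the curvature is white noise. It lies just outside the scaling-critical space $H^{-1/2}$, while the equation of order $n$ contains the $n$-th power of $k$.

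The known results are as follows. Bourgain proved invariance under the MKdV equation of a measure one derivative smoother than white noise [6], and Chapouto and Forlano reached every positive regularity in the defocusing case [7]. White noise is invariant for the KdV equation [8] and is a weak limit of invariant measures for the MKdV equation [9]. Recently Deya constructed a flow preserving it for the defocusing cubic Schrödinger equation [10]. On the deterministic side, the third-order equation has been solved in $L^2$ and in Fourier–Lebesgue spaces on the circle [11,12], and in $H^s$, $s>-1/2$, on the line [13]. The whole hierarchies have been treated on the line at subcritical regularity [14,15]. I know of no construction of the MKdV flows of order five or more for white noise or for polygons.

The purpose of this article is to construct all of them. Let $\phi$ be the tangent angle, and write the flow of odd order $n$ as $\partial_t\phi=g_n[k]$. I will find conserved quantities $c_{nj}$, with $c_{nn}>0$, such that the equations

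$$\partial_{t_n}\phi=c_{nn}g_n+c_{n,n-2}\,g_{n-2}+\dots+c_{n1}g_1,\qquad n=1,3,5,\dots \tag{1-1}$$

have the following properties.

* They extend to commuting global flows on the *taut* curves defined in §2, continuously for the $L^2$ distance between unit tangents. For Hölder tangents, and hence for thermal curves, one may normalize $c_{nn}=1$ (Theorem 3).
* They preserve periodic white noise and the Gibbs measure of the closed elastica, even after conditioning on the spectral curve (Theorem 4).
* On a $C^1$ curve they are independent unless the curve has finite genus (Theorem 5).

For $n=3$ the counterterm only slides the origin of arclength, as in the usual renormalized MKdV equation. For $n\ge5$ the counterterms change the shape of the curve, and the main work is to control them at every order.

Several ideas are borrowed. Approximation by commuting flows is due to Killip and Vişan [16], and the factorization in Lemma 4 is that of Adler, Kostant and Symes; see [17]. Spectral curves of infinite genus were studied in [18]. Harmonic functions were used as generalized Abelian integrals for the KdV hierarchy, under summability conditions on the gaps, in [19]. The iteration over scales follows the Liouville theorems of homogenization [20]. Tautness is a form of the Hambly–Lyons recovery of length from hyperbolic development [21,22]. The $L^2$ topology modulo sliding was used for vortex filaments by Jerrard and Smets [23].

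In §2, I describe the spectral curve of a rough elastica. In §3, I construct the motions, determine the space of times, and then treat the Gibbs measure. §4 discusses the result.

## §2. Shape of Elastica and Its Spectral Curve

By scaling, let the length be one. A curve $X(s)\in\mathbb C$ is determined up to translation by its tangent $T=\partial_sX=e^{i\phi}$, and $k=\partial_s\phi$. Let $\mathcal M$ be the set of measurable 1-periodic $T$ with $|T|=1$, with the $L^2$ metric. The curve is closed when $\int_0^1T\,ds=0$; I impose this only at the end. For continuous $T$, the turning number $m$ is given by $\phi(s+1)=\phi(s)+2\pi m$.

Consider the linear problem

$$\partial_s\Psi=\frac\lambda2A\Psi,\quad\Psi(0)=I,\qquad A=\begin{pmatrix}\operatorname{Re}T&\operatorname{Im}T\\ \operatorname{Im}T&-\operatorname{Re}T\end{pmatrix},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}. \tag{2-1}$$

Here $A^2=I$, $AJ=-JA$ and $\partial_\phi A=JA$. Put
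$$M(s,\lambda)=\Psi(s+1)\Psi(s)^{-1},\qquad \Delta(\lambda)=\tfrac12\operatorname{tr}M,\qquad N=M-\Delta .$$
Throughout, $x=\operatorname{Re}\lambda$. Then

$$N^2=\Delta^2-1,\qquad\partial_sN=\frac\lambda2[A,N],\qquad\|M^{\pm1}\|^2\le e^{|x|}. \tag{2-2}$$

A function $g(\lambda)$ is *real* if $g(\bar\lambda)=\overline{g(\lambda)}$. A matrix function is *symmetric* if it is real and $g(-\lambda)=Jg(\lambda)J^{-1}$. The matrices $\Psi,M,N$ are symmetric, and $\Delta$ is even and real. Since $JgJ^{-1}=(g^\top)^{-1}$ on $SL_2$, a symmetric $SL_2$-valued function is unitary on the imaginary axis.

For smooth $T$ and $R=aA+bJA+cJ$, the equation $\partial_sR=\frac\lambda2[A,R]$ reads

$$a_s=kb,\qquad b_s+ka=-\lambda c,\qquad c_s=-\lambda b. \tag{2-3}$$

It has a unique formal solution $R=\sum_{j\ge0}R_j\lambda^{-j}$ with $R_0=A$ and $R^2=I$. In it, $c=-\sum_{n\text{ odd}}g_n\lambda^{-n}$, where

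$$g_1=k,\qquad g_3=k_{ss}+\tfrac12k^3,\qquad\partial_sg_{n+2}=(\partial_s^2+\partial_sk\,\partial_s^{-1}k)\,\partial_sg_n .$$

The equations $\partial_t\phi=g_n$ form the hierarchy (3-17) of [1], up to the sign of time.

I use the standard asymptotics for smooth potentials [24, Part I, Ch. I]. Let $\mathcal G$ be the set of large $\lambda$ at distance at least 1 from $2\pi i\mathbb Z$. It contains the circles $|\lambda|=(2j+1)\pi$ for large $j$. On $\mathcal G$ one has $\Delta=(-1)^m\cosh(\lambda/2)+O(e^{|x|/2}/|\lambda|)$, and $\sqrt{\Delta^2-1}$ has an odd real branch $y_*$ with

$$y_*=(-1)^m\sinh\frac\lambda2\,\bigl(1+O(|\lambda|^{-1})\bigr),\qquad\frac N{y_*}=\sum_{j\le l}R_j\lambda^{-j}+O(|\lambda|^{-l-1}). \tag{2-4}$$

This holds for every $l$, uniformly on $C^\infty$-bounded sets of $T$. The expansion of $\log|\Delta|$ at $+\infty$ gives the conserved integrals $\int((\partial_s^jk)^2+\cdots)ds$. By the Gagliardo–Nirenberg inequality, smooth curves with a common $\Delta$ therefore form a $C^\infty$-bounded set.

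I now pass to rough curves. Call $T\in\mathcal M$ **taut** if

$$\limsup_{\kappa\to+\infty}\kappa^{-1}\log\Delta(\kappa)^2=1. \tag{2-5}$$

Its spectral curve, with the branch points and singular points removed, is
$$\Sigma=\{(\lambda,y):y^2=\Delta(\lambda)^2-1\ne0\}.$$
Let $\Sigma_+$ be the part over $x>0$. On this half-plane define

$$q=\log|\Delta+y|^2,\qquad d=x-|q|,\qquad\Lambda=x-\log|\Delta^2-1|. \tag{2-6}$$

The eigenvalues of $M$ are $\Delta\pm y$, so $q$ is odd in $y$. By (2-2), $d$ and $\Lambda$ are nonnegative superharmonic functions of $\lambda$. The function $d$ is continuous, equals $x$ on the null set $\mathcal S=\{\Delta\in[-1,1]\}$, and is harmonic elsewhere. Condition (2-5) says that $d(\kappa)/\kappa$ and $\Lambda(\kappa)/\kappa$ tend to zero along a sequence $\kappa\to\infty$.

Let $D_r=\{|\lambda|<r,\ x>0\}$. Let $\|f\|_r$ be the root mean square of $f$ over $D_r$, and put
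$$\langle f\rangle_r=\int_{-\pi/2}^{\pi/2}f(re^{i\theta})\cos\theta\,d\theta .$$
For $|\lambda|\le r/2$, the Poisson kernel of $D_r$ on its arc is comparable to $(x/r)\cos\theta$. Thus, if $u\ge0$ is subharmonic, bounded on bounded sets and zero on the imaginary axis,

$$u(\lambda)\le C\,\frac xr\,\langle u\rangle_r\qquad(|\lambda|\le r/2). \tag{2-7}$$

Isolated exceptional points do not affect this inequality [25]. Similarly, a superharmonic $v\ge0$ satisfies

$$\langle v\rangle_r\le C\,r\,v(\kappa)/\kappa\qquad(r\ge2\kappa). \tag{2-8}$$

In particular, $\langle\Lambda\rangle_r=o(r)$ for a taut curve. Define
$$\delta(r)=r^{-1}+\sup_{\rho\ge r}\|d\|_\rho/\rho .$$
Since $d^2\le xd$, (2-8) gives

$$\delta(r)^2\le C\bigl(d(\kappa)/\kappa+\kappa/r\bigr)\qquad(r,\kappa\ge1). \tag{2-9}$$

**Lemma 1.**
(i) *If $T_j\to T$ and all these curves are taut, then $\sup_j\delta_j(r)\to0$ as $r\to\infty$.*

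(ii) *If $\phi$ is piecewise continuous with jumps smaller than $\pi$, then $T$ is taut.*

(iii) *On a bounded set of $\alpha$-Hölder angles, $\delta(r)\le Cr^{-\gamma}$ for $r\ge1$, with $\gamma=\gamma(\alpha)>0$.*

*Proof.* Statement (i) follows from (2-9), because $d_j(\kappa)\to d(\kappa)$ for each $\kappa$.

For $\lambda=\kappa>0$, write a real solution of (2-1) as $\psi=|\psi|(\cos\frac\vartheta2,\sin\frac\vartheta2)^\top$. Then
$$\vartheta_s=\kappa\sin(\phi-\vartheta),\qquad(\log|\psi|^2)_s=\kappa\cos(\phi-\vartheta).$$
For (ii), choose a smooth $\tilde\phi$ with $\phi-\tilde\phi$ periodic and $|\phi-\tilde\phi|\le a<\pi/2$. For large $\kappa$ the strip $|\vartheta-\tilde\phi|\le\pi/2$ is forward invariant. It therefore contains a solution with $\vartheta-\tilde\phi$ periodic, which gives an eigenvector of $M$. Since $|\vartheta-\phi|\le a+\pi/2<\pi$, the first equation forces $\vartheta\to\phi$ at each continuity point as $\kappa\to\infty$. The second then gives $|q(\kappa)|/\kappa\to1$.

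For (iii), mollify at scale $1/\kappa$, so that $|\phi-\tilde\phi|\le\epsilon=C\kappa^{-\alpha}$ and $|\tilde\phi_s|\le\kappa\epsilon/2$. For large $\kappa$ the strip $|\vartheta-\tilde\phi|\le2\epsilon$ is invariant, whence $d(\kappa)/\kappa\le1-\cos3\epsilon$. Take $\kappa=\sqrt r$ in (2-9). ∎

## §3. Statistical Mechanics of Elastica

Let $\mathcal H=\mathcal H(\Delta)$ be the space of real-valued harmonic functions on $\Sigma$ which are bounded over bounded sets of $\lambda$ and satisfy

$$h(\bar\lambda,\bar y)=h(-\lambda,y)=-h(\lambda,-y)=h(\lambda,y). \tag{3-1}$$

A function with these properties over a disc $|\lambda|<r$ is called *admissible* there.

By (3-1), $h$ vanishes over the imaginary axis, so $|h|$ is a function of $\lambda$ to which (2-7) applies. Conversely, a bounded harmonic function over $D_r$ which tends to zero at the axis can be *symmetrized*: take its part that is odd in $y$ and even under conjugation, and extend it by Schwarz reflection. The result is admissible.

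When $\Delta_j\to\Delta$, convergence $h_j\to h$ will mean locally uniform convergence on $\Sigma$, along branches $y_j\to y$, together with uniform bounds over bounded sets. Any sequence with such bounds has a convergent subsequence.

### Motion of Rough Elastica

I first show that every $h\in\mathcal H$ is the time of a motion.

An *intertwiner* from $T$ to $\tilde T$ is an $SL_2(\mathbb C)$-valued function $G(s,\lambda)$, periodic in $s$, holomorphic and symmetric for $\lambda$ in a disc or in the whole plane, such that

$$G(s,0)=I,\qquad G(s,\lambda)\Psi(s,\lambda)=\tilde\Psi(s,\lambda)G(0,\lambda). \tag{3-2}$$

Then $\tilde M=GMG^{-1}$, so $\tilde\Delta=\Delta$. Since $M=I+\frac\lambda2\int A\,ds+O(\lambda^2)$, also $\int\tilde T\,ds=\int T\,ds$. In particular closed curves stay closed.

Let $T$ be taut and fix $s$. On $\Sigma_+$, the matrix $\Pi=N+y$ has rank one, and $2|y|\le\|\Pi\|\le2e^{x/2}$. With $v$ spanning its image, put

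$$w_G=\log\frac{|Gv|^2}{|v|^2},\qquad\Lambda_T=x-\log\frac{\|\Pi\|^2}4\in[0,\Lambda].$$

The function $w_G$ is additive under composition of intertwiners, and $|w_G|\le\log\|G\|^2$. Moreover $w_G-\Lambda_T=\log\|G\Pi\|^2-x-\log4$. Applying this identity also to $G^{-1}$ shows that

$$w_G-\Lambda_T\quad\text{and}\quad-w_G-\Lambda_{\tilde T}\quad\text{are subharmonic.} \tag{3-3}$$

I say that an entire intertwiner **has time $h$** if $|w_G-h|\le C\Lambda$ on $\Sigma_+$ for all $s$ and some constant $C$.

**Lemma 2.** *Let $W$ be continuous on $\Sigma_+$, bounded over bounded sets, and zero over the imaginary axis. Suppose that $W$ is uniformly bounded over a sequence of semicircles with radii tending to infinity. If $W-\Lambda_T$ and $-W-\Lambda_{\tilde T}$ are subharmonic, then $|W|\le\Lambda$.*

*Proof.* Apply (2-7) to the maximum of $(W-\Lambda_T)^+$ over the two sheets, and let $r\to\infty$ along the sequence. This gives $W\le\Lambda_T$. Likewise $-W\le\Lambda_{\tilde T}$. ∎

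**Lemma 3.**
(i) *A taut $T$ and a time $h$ determine at most one pair $(\tilde T,G)$.*

(ii) *Let $T_j\to T$, all taut. Let $G_j$ be intertwiners from $T_j$ to $\tilde T_j$ over discs exhausting $\mathbb C$. Suppose that $|w_{G_j}-h_j|\le\Lambda_j$, where $h_j$ is admissible over the $j$-th disc and $h_j\to h$. Then $\tilde T_j$ converges in $\mathcal M$, and $G_j$ converges locally uniformly to an intertwiner $G$ with $|w_G-h|\le\Lambda$.*

*Proof.* From $2yG=G\Pi(\lambda,y)-G\Pi(\lambda,-y)$ one gets
$$\log\|G\|^2\le\max_{\pm}w_G(\lambda,\pm y)+\Lambda+\log4 .$$
If $|w_G-h|\le C\Lambda$, then (2-7) gives

$$\log\|G(s,\lambda)\|^2\le C'\frac xr\bigl(\langle|h|\rangle_r+\langle\Lambda\rangle_r+1\bigr)\qquad(\lambda\in D_{r/2}). \tag{3-4}$$

The left half-plane is covered by $\|G(-\lambda)\|=\|G(\lambda)\|$.

(i) The quotient of two intertwiners of time $h$ has time 0. Let $r\to\infty$ in (3-4) and use $\langle\Lambda\rangle_r=o(r)$. The quotient is bounded and entire, so it equals $I$.

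(ii) By (3-4) and (2-8), the $G_j$ are locally uniformly bounded. Along a subsequence, $G_j(0,\cdot)$ converges and $\tilde T_j$ converges weakly to some $\tilde T$ with $|\tilde T|\le1$. By Arzelà–Ascoli and the integral form of (2-1), $\tilde\Psi_j$ converges to the solution for $\tilde T$. Thus $G_j(s,\cdot)$ converges for all $s$, and (3-2) and the bound on $w$ pass to the limit.

Now
$$\Delta(\kappa)^2=\tilde\Delta(\kappa)^2\le\exp\Bigl(\kappa\int_0^1|\tilde T|\,ds\Bigr).$$
Tautness forces $|\tilde T|=1$ almost everywhere, so the convergence is strong. By (i), the whole sequence converges. ∎

To produce intertwiners, let $Q=\sum Q_j\lambda^j$ be a traceless, symmetric, periodic solution of $\partial_sQ=\frac\lambda2[A,Q]$. Symmetry gives $Q_0=-fJ$ with $f$ real. Put $Q_+=\sum_{j\ge1}Q_j\lambda^j$. Comparing coefficients gives
$$\partial_sQ_+-\tfrac\lambda2[A,Q_+]=\lambda fJA .$$
This is the compatibility condition for the system

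$$\partial_tT=ifT,\qquad\partial_tG=\tfrac12Q_+G,\qquad G|_{t=0}=I. \tag{3-5}$$

Indeed, $\partial_sG-\frac\lambda2(A(t)G-GA(0))$ solves the same linear equation in $t$ as $G$, with zero initial value. So $G$ is an intertwiner from $T(0)$ to $T(t)$. The choice $Q=\lambda^nR$ gives $f=g_n$.

Another choice is $Q=FN$, where $F$ is even, real and holomorphic near a circle $|\lambda|=K$, and the Laurent expansion is taken on that circle. Then $T\mapsto f$ is bounded and Lipschitz from $\mathcal M$ to $L^\infty$. Hence (3-5) defines a global flow $\Xi_F^t$ on $\mathcal M$, continuous in $T$ and in $F$ (for the uniform norm on the circle). It preserves $\Delta$ and $\int T\,ds$. It also preserves smoothness, because $f$ has one more derivative than $T$.

**Lemma 4.** *Let $T$ be taut and $h\in\mathcal H$, and suppose that $\Delta^2\ne1$ on $|\lambda|=K$. There is an $F$, depending only on $\Delta,h,K$, such that the intertwiner from $T$ to $\Xi_F^1T$ satisfies $|w_G-h|\le\Lambda$ over $D_K$.*

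*Proof.* The even function $\Delta^2-1$ has an even number of zeros in the disc. So $y$ has a single-valued branch on a thin annulus around the circle. There $h(\lambda,y(\lambda))$ is harmonic and vanishes on the imaginary axis. It is therefore odd in $x$ and has mean zero on circles. Thus it equals $\operatorname{Re}\Theta$ for a unique holomorphic $\Theta$ without constant Laurent term. By (3-1) and this uniqueness, $F=\Theta/y$ is even and real. On both sheets, $\operatorname{Re}(Fy)=h$.

Along (3-5) one has $Q(t)=GQ(0)G^{-1}$. Hence $G^-=G\exp(-tQ(0)/2)$ satisfies
$$\partial_tG^-=-\tfrac12(Q-Q_+)G^- .$$
It follows that $G^-$ extends to the exterior of the circle, including $\infty$, as a holomorphic symmetric $SL_2$-valued function. By analytic continuation it conjugates $M$ to $\tilde M$ there, so (3-3) holds for $G^-$ as well.

At $t=1$, $w_G-h=w_{G^-}$ over the annulus. Define $W=w_G-h$ inside and $W=w_{G^-}$ outside. This function is bounded and satisfies the hypotheses of Lemma 2. ∎

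Let $K\to\infty$ in Lemma 4 and apply Lemma 3. Together with the additivity of $w$, this proves the following.

**Theorem 1.** *For every taut $T$ and every $h\in\mathcal H(\Delta)$, there is exactly one curve $\Phi^hT$ joined to $T$ by an intertwiner of time $h$. The intertwiner satisfies $|w_G-h|\le\Lambda$. The maps $\Phi^h$ preserve $\Delta$ and $\int T\,ds$, and*
$$\Phi^h\Phi^{h'}=\Phi^{h+h'} .$$
*If $T_j\to T$, all taut, and $h_j\to h$, then $\Phi^{h_j}T_j\to\Phi^hT$.*

For smooth curves these motions include the classical hierarchy.

**Lemma 5.** *Let $T$ be smooth, and let $P=\sum p_n\lambda^n$ be an odd real polynomial. There is a unique $h_P\in\mathcal H$ with $h_P(\lambda,y_*)=\operatorname{Re}P+O(1)$ on $\mathcal G$. The equation $\partial_t\phi=\sum p_ng_n$ has a unique global smooth solution starting from $T$, and it equals $\Phi^{th_P}T$.*

*Proof.* Take $F=P/y_*$ on $|\lambda|=(2j+1)\pi$. The curves $\Xi^t_FT$ share $\Delta$, so they lie in a $C^\infty$-bounded set. By (2-4), on these curves $f-\sum p_ng_n\to0$ uniformly as $j\to\infty$. Arzelà–Ascoli gives a global smooth solution.

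For any smooth solution, define $G_t$ by (3-5) with $Q=PR$. On $\mathcal G$ one has $Q_+=PN/y_*+O(1)$. Differentiating $\log|G_tv|^2$ in $t$ gives, for bounded $t$,

$$w_{G_t}(\lambda,\pm y_*)=\pm t\operatorname{Re}P+O(1)\quad\text{on }\mathcal G. \tag{3-6}$$

Put $w=w_{G_1}$ and $\tilde T=T(1)$. Over $D_K$ one has $|w|\le Bx$ for some $B$. By (3-3), the function $\max(w-\Lambda_T,-Bx)$ is subharmonic and lies below the superharmonic function $\min(w+\Lambda_{\tilde T},Bx)$. Its least harmonic majorant therefore vanishes at the axis and differs from $w$ by at most $\Lambda$.

Now $\Lambda=O(1)$ on $\mathcal G$. After symmetrization, the majorant equals $\pm\operatorname{Re}P+O(1)$ over $\mathcal G\cap D_K$, uniformly in $K$. The maximum principle gives local bounds, and a subsequence as $K\to\infty$ yields $h_P$. Uniqueness of $h_P$ follows from (2-7).

Finally, by (3-6), Lemma 2 applies to $W=w_{G_t}-th_P$. Thus $G_t$ has time $th_P$. ∎

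### Moduli of Times

For a rough curve the expansion (2-4) is unavailable, so $h_P$ cannot be defined by its principal part. I therefore classify times by their growth.

Let $h^\circ$ be the value of $h$ on the sheet $q>0$, defined for $x>0$ off $\mathcal S$. Write $\|h\|_r=\|h^\circ\|_r$. This is a Hilbert norm, since $h^2$ is real analytic on a connected set. For odd $n$ put

$$\mathcal H_n=\{h\in\mathcal H:\|h\|_r=O(r^{n+1})\},\qquad\mathcal P_n=\operatorname{span}\{\operatorname{Re}\lambda^j:j=1,3,\dots,n\}.$$

By (2-7), $\mathcal H_{-1}=0$. The functions $\operatorname{Re}\lambda^j$, $j$ odd, are orthogonal on every $D_r$. Hence $\|p\|_{\theta r}\ge\theta^n\|p\|_r$ for $p\in\mathcal P_n$ and $\theta\le1$. In this subsection, constants $C$ depend only on $n$.

**Lemma 6.**
(i) *Let $h$ be admissible over $|\lambda|<r$, with $|h|\le Bx$ on $D_r$. There is an odd real holomorphic function $P$ on the disc with $|\operatorname{Re}P|\le Bx$ and*

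$$|h^\circ-\operatorname{Re}P|\le2Bd\quad\text{on }D_r\setminus\mathcal S. \tag{3-7}$$

(ii) *Conversely, for every such $P$ there is an admissible $h$ satisfying (3-7).*

*Proof.* (i) Off $\mathcal S$, put
$$f_-=\max(h^\circ-2Bd,\,-Bx),\qquad f_+=\min(h^\circ+2Bd,\,Bx).$$
On $\mathcal S$ put $f_\pm=\pm Bx$. At a point of $\mathcal S$ one has $d=x$, so the upper limit of $h^\circ-2Bd$ there is at most $-Bx$. By the gluing lemma [25], $f_-$ is subharmonic on all of $D_r$. Likewise $f_+$ is superharmonic, and $f_-\le f_+$. The least harmonic majorant of $f_-$ lies between them. It is even under conjugation and vanishes on the axis, so reflection gives $P$.

(ii) Use the same formulas on $\Sigma_+$, with $\operatorname{sign}(q)\operatorname{Re}P$ in place of $h^\circ$. Take a harmonic function between $f_-$ and $f_+$ and symmetrize it. This preserves the two bounds. ∎

Let $h$ be admissible over $|\lambda|<r$. Averaging (2-7) over radii between $r/2$ and $r$ gives $|h|\le C\|h\|_r\,x/r$ on $D_{r/4}$. Apply Lemma 6(i) there, and truncate the Taylor series of $P$ at degree $n$. Since $P$ is odd, this yields $p\in\mathcal P_n$ with

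$$\|h^\circ-p\|_{\tau r}\le C\bigl(\tau^{n+2}+\delta(\tau r)\bigr)\|h\|_r\qquad(0<\tau\le1/8). \tag{3-8}$$

**Lemma 7.** *There is $\theta=\theta(n)\le1/8$ with the following property. If $\delta(r_0)\le\theta^{2n+4}$ and $\theta^2r\ge r_0$, then*

$$\|h\|_r\le\theta^{-n-3/2}\|h\|_{\theta r}\quad\Longrightarrow\quad\|h\|_{\theta r}\le\theta^{-n-1/2}\|h\|_{\theta^2r}. \tag{3-9}$$

*Proof.* Use (3-8) with $\tau=\theta$ and $\tau=\theta^2$. Under the premise, the errors are at most $C\theta^{1/2}\|h\|_{\theta r}$ and $C\theta^{n+5/2}\|h\|_{\theta r}$ respectively. Therefore
$$\|h\|_{\theta^2r}\ge\theta^n\|p\|_{\theta r}-C\theta^{n+5/2}\|h\|_{\theta r}\ge\theta^n(1-C\theta^{1/2})\|h\|_{\theta r}.$$
Take $\theta$ small. ∎

The conclusion of (3-9) implies its premise at the next smaller scale. So a growth bound at one large radius propagates down to $r_0$.

**Theorem 2.** *For every taut curve, $\dim\mathcal H_n=(n+1)/2$. Let $\pi_r$ be the orthogonal projection of $L^2(D_r)$ onto $\mathcal P_n$, and put $\epsilon(r)=C\delta(r)^{1/(n+2)}$. For $h\in\mathcal H_n$ and $\rho\ge r\ge r_0$,*

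$$\|h\|_\rho\le C(\rho/r)^{n+1/2}\|h\|_r,\qquad\|h^\circ-\pi_rh^\circ\|_r\le\epsilon(r)\|h\|_r. \tag{3-10}$$

*Proof.* Let $0\ne h\in\mathcal H_n$. The premise of (3-9) holds at infinitely many of the radii $r\theta^{-i}$, since otherwise $h$ would grow with exponent at least $n+3/2$. Iterating downward gives the first inequality of (3-10) at these radii. The other radii follow because $\rho\|h\|_\rho$ is nondecreasing.

Next apply (3-8) at radius $r/\tau$, with $\tau=\delta(r)^{1/(n+2)}$. The error is at most
$$C\tau^{n+2}\tau^{-n-1/2}\|h\|_r\le C\tau\|h\|_r ,$$
which is the second inequality. Once $\epsilon(r)<1$, the map $h\mapsto\pi_rh^\circ$ is injective. Hence $\dim\mathcal H_n\le(n+1)/2$.

For the converse, let $K=r_0\theta^{-i}$. Apply Lemma 6(ii) on $D_K$ to $P=(\lambda/K)^j$, $j=1,3,\dots,n$, with $B=j/K$. The resulting functions differ from $\operatorname{Re}(\lambda/K)^j$ by at most $2j\delta(\theta K)$ in both norms $\|\cdot\|_K$ and $\|\cdot\|_{\theta K}$. The Gram matrices of the $\operatorname{Re}(\lambda/K)^j$ in these norms do not depend on $K$.

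So, for large $K$, the span of these functions has dimension $(n+1)/2$, and each of its elements satisfies the premise of (3-9) at $r=K$. Each element then obeys
$$\|h\|_\rho\le C(\rho/r_0)^{n+1/2}\|h\|_{r_0}\qquad(r_0\le\rho\le K).$$
Choose a basis orthonormal for $\|\cdot\|_{r_0}$. By (2-7) it is locally bounded, uniformly in $K$. A subsequence converges to $(n+1)/2$ orthonormal elements of $\mathcal H_n$. ∎

Thus exactly one new time appears at each odd order, however rough the taut curve is. It remains to choose these times continuously.

For $h\in\mathcal H_n$, write $\pi_rh^\circ=a(r)\operatorname{Re}\lambda^n+l_r$ with $l_r\in\mathcal P_{n-2}$. Let $\xi(r)$ and $\eta(r)$ be the $\|\cdot\|_r$-norms of the two terms. For large $r$, (3-10) gives $\|h\|_r\le2(\xi+\eta)$ and
$$\|\pi_{2r}h^\circ-\pi_rh^\circ\|_r\le C\epsilon(r)(\xi+\eta).$$
By orthogonality, $\eta(2r)\le2^{n-2}\bigl(\eta+C\epsilon(r)(\xi+\eta)\bigr)$. The norm of $\operatorname{Re}\lambda^n$, on the other hand, is multiplied by $2^n$. So, once $\epsilon(r)$ is small, every $h\ne0$ satisfies

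$$\eta(r)\le\xi(r)\quad\Longrightarrow\quad\Bigl|\frac{a(2r)}{a(r)}-1\Bigr|\le C\epsilon(r)\ \text{ and }\ \eta(2r)\le\tfrac12\xi(2r). \tag{3-11}$$

If $\eta>\xi$ at all large dyadic radii, then $\eta(2r)\le2^{n-1}\eta(r)$ there, and $h\in\mathcal H_{n-2}$. Hence, for $h\notin\mathcal H_{n-2}$, the sequence $a(2^i)$ eventually has a constant sign.

Define $h_n\in\mathcal H_n$ by three conditions:

* $\|h_n\|_1=1$;
* $h_n$ is orthogonal to $\mathcal H_{n-2}$ for this norm;
* its eventual sign is positive.

It depends only on $\Delta$. For $\mathbf t=(t_1,t_3,\dots)$ with finitely many nonzero entries, put

$$\Phi_{\mathbf t}T=\Phi^{\sum t_nh_n}\,T. \tag{3-12}$$

**Theorem 3.**
(i) *The maps $\Phi_{\mathbf t}$ act on the taut curves, satisfy $\Phi_{\mathbf t}\Phi_{\mathbf t'}=\Phi_{\mathbf t+\mathbf t'}$, and preserve $\Delta$ and $\int T\,ds$. The action of any finite number of the times is jointly continuous in $(\mathbf t,T)$.*

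(ii) *On smooth curves, the $t_n$-flow is the classical flow (1-1), with coefficients $c_{nj}=c_{nj}(\Delta)$ and $c_{nn}>0$. The action (3-12) is the unique continuous extension of these flows.*

(iii) *Let smooth angles $\phi_j$ be bounded in $C^\alpha$, $\alpha>0$, and converge uniformly to $\phi$. Then $c_{nn}(\Delta_j)$ tends to a positive limit $c_{nn}(\Delta)$. The tangents of the solutions of*

$$\partial_t\phi=g_n+\sum_{l<n}\frac{c_{nl}}{c_{nn}}\,g_l \tag{3-13}$$

*with data $\phi_j$ converge in $L^2$, locally uniformly in $t$, to $\Phi^{th_n/c_{nn}}T$.*

*Proof.* (i) By Theorem 1, it suffices to show that $h_n^{(j)}\to h_n$ when $T_j\to T$. By Lemma 1(i), $r_0$ and $\epsilon(r)$ can be chosen uniformly in $j$. By (3-10) and (2-7), any sequence in $\mathcal H_n(\Delta_j)$ with bounded $\|\cdot\|_{r_0}$ has a subsequence converging to an element of $\mathcal H_n(\Delta)$. Inner products converge too, by bounded convergence.

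The norms $\|h_n^{(j)}\|_{r_0}$ are bounded. Otherwise, dividing by them would give a nonzero limit with $\|\cdot\|_1=0$. So, along a subsequence, $h_1^{(j)},\dots,h_n^{(j)}$ converge to an orthonormal system adapted to the flag $\mathcal H_1\subset\dots\subset\mathcal H_n$. By Theorem 2, the limit of $h_n^{(j)}$ is $\pm h_n$.

Fix a large dyadic $r$ at which $\eta\le\xi/2$ for this limit. For large $j$, $\eta_j(r)\le\xi_j(r)$. By (3-11), $a_j(r)$ already has its eventual sign, which is positive. So the limit is $+h_n$.

(ii) For smooth $T$, Lemma 5 and the maximum principle give $h_P\in\mathcal H_n$ when $\deg P\le n$. For $x\ge1$ and $|\lambda|$ large, $y_*$ is the sheet $q>0$. Thus $\|h_P^\circ-\operatorname{Re}P\|_r=o(r^n)$. The map $P\mapsto h_P$ is linear and injective, so by Theorem 2,
$$h_n=h_P\quad\text{for some }P=\sum_{j\le n}c_{nj}\lambda^j,\qquad c_{nn}\neq0 .$$
Moreover $c_{nn}=\lim a(r)$, so $c_{nn}>0$. Lemma 5 identifies the flow. The extension is unique because smooth $T$ are dense in $\mathcal M$.

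(iii) By Lemma 1(iii), $\sum_i\epsilon(2^i)$ converges uniformly in $j$. By (3-11), the products of the ratios $a_j(2^{i+1})/a_j(2^i)$, started at the radius fixed in (i), converge to nonzero limits uniformly for large $j$. Since $a_j(r)\to a(r)$ for each $r$, it follows that $c_{nn}(\Delta_j)\to\lim_ia(2^i)>0$. The last assertion follows from (i). ∎

### Partition Function

Fix $\beta>0$ and $m\in\mathbb Z$. Write $\phi=2\pi ms+\chi$ with $\chi$ periodic. Let $\nu$ be the law of $T$ when the mean of $\chi$ is uniform modulo $2\pi$ and its other Fourier modes are independent Gaussians with weight $\exp(-\beta\int\chi_s^2\,ds)$. Under $\nu$, the curvature is white noise conditioned on $\int k\,ds=2\pi m$.

To close the curve, consider the diffusion $(X,\phi)$ in which $\phi$ is a Brownian motion of variance $s/2\beta$ and $\partial_sX=e^{i\phi}$. It satisfies Hörmander's condition, so it has a smooth transition density $p_s$ [26]. The partition function, normalized by that of the open chain, is

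$$Z_m(\beta)=p_1\bigl((0,0),(0,2\pi m)\bigr).$$

Such a density is positive at any point reached by a control at which the endpoint map is a submersion [27]. Here the differential is $\delta\phi\mapsto(i\int e^{i\phi}\delta\phi\,ds,\ \delta\phi(1))$, which is onto at every smooth closed curve. Hence $Z_m(\beta)>0$.

Let $\nu_\epsilon$ be $\nu$ conditioned on $|\int T\,ds|<\epsilon$. On the arc $[0,1-\tau]$, its density with respect to the free diffusion is a ratio of averages of $p_\tau$ and $p_1$. This ratio converges boundedly as $\epsilon\to0$. Indeed, $X$ stays in a compact set, and $p_\tau$ is dominated by the continuous density of the diffusion on $\mathbb C\times S^1$.

By shift invariance, the laws converge in total variation on every proper arc. Two overlapping arcs cover the circle, so $\nu_\epsilon$ converges weakly for the uniform topology. The limit $\mu$ is the **Gibbs measure of the closed elastica**. On proper arcs it is absolutely continuous with respect to Wiener measure. Thus $\phi$ is almost surely Hölder continuous and nowhere differentiable, and Theorem 3(iii) applies to its mollifications.

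Disintegrate $\mu$ over the spectral curves:

$$\mu=\int\mu_\Delta\,\varpi(d\Delta). \tag{3-14}$$

**Theorem 4.** *For every $\beta>0$ and $m\in\mathbb Z$, and for $\varpi$-almost every $\Delta$, the measure $\mu_\Delta$ is invariant under $\Phi^h$ for all $h\in\mathcal H(\Delta)$. In particular, $\mu$ is invariant under the whole renormalized hierarchy (3-12), and under the limits of the flows (3-13). The same holds for the white noise measure $\nu$.*

*Proof.* I first show that $\Xi_F^t$ preserves $\nu$ for fixed $F$. For smooth $\phi$, write $N=aA+bJA+cJ$, so that (2-3) holds. Let $(\cdot)_0$ denote the constant Laurent coefficient, and put $H_F=(F\Delta)_0$. Then $f=-(Fc)_0$. Variation of (2-1) gives $\delta\Delta/\delta\phi=\frac\lambda4\operatorname{tr}(MJA)=\lambda b/2$. Hence

$$\partial_sf=2\,\frac{\delta H_F}{\delta\phi},\qquad k\,\partial_sf=\partial_s(\lambda Fa)_0. \tag{3-15}$$

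Let $\mathrm{pr}_l$ be the projection onto Fourier modes of order at most $l$, and consider
$$\partial_t\chi=\mathrm{pr}_l\,f[\,2\pi ms+\mathrm{pr}_l\chi\,].$$
The high modes do not move. The velocity does not depend on the mean of $\chi$, because a rotation of the curve conjugates $N$ by a matrix commuting with $J$. By the first identity in (3-15), the nonzero low modes form a Hamiltonian system with constant symplectic form, so Lebesgue measure is preserved. By the second, $\int(\mathrm{pr}_l\chi_s)^2ds$ is conserved.

Thus the truncated flow preserves $\nu$. Since $f$ is Lipschitz on $L^2$, Gronwall's inequality shows that it converges pointwise to $\Xi_F^t$ as $l\to\infty$. So $\Xi_F^t$ preserves $\nu$.

The flow $\Xi_F^t$ conserves $\int T\,ds$, so it preserves $\nu_\epsilon$. Being continuous on $\mathcal M$, it preserves $\mu$. It also conserves $\Delta$. By uniqueness of disintegration, it preserves almost every $\mu_\Delta$.

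Apply this to $\Xi_F^1$ for the countably many even Laurent polynomials $F$ with rational coefficients. Every allowed $F$ is a uniform limit of these on its circle. Hence, outside a single null set of $\Delta$, the measure $\mu_\Delta$ is invariant under all $\Xi_F^1$. On the curves with a given $\Delta$, Lemmas 3 and 4 express $\Phi^h$ as a pointwise limit of such maps, with $F$ independent of the curve. Bounded convergence gives the invariance under $\Phi^h$. The same disintegration argument applies to $\nu$. ∎

Finally, I show that the renormalization does not collapse the hierarchy.

**Theorem 5.** *Let $T$ be continuous and $0\ne h\in\mathcal H_n$. If $\Phi^{th}T=e^{i\omega t}T$ for all $t$, then $T$ is real analytic and of finite genus. Consequently, for $\mu$-almost every curve and every $n$, the stabilizer of the curve in the group of times $(t_1,t_3,\dots,t_n)$ and rotations is discrete.*

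*Proof.* Let $G_t$ be the intertwiner of time $th$, and put $U_t=e^{-\omega tJ/2}G_t$. By Lemma 3, $U_t$ is a continuous one-parameter group. So $U_t=e^{tV}$, where $V$ is entire in $\lambda$, traceless, symmetric and periodic. It commutes with $N$ and satisfies $\partial_sV=\frac\lambda2[A,V]$.

Write $V=\Theta N/2y$ on $\Sigma$. Then $w_{G_t}=t\operatorname{Re}\Theta$. Since $|w_{G_t}-th|\le\Lambda$ for all $t$, it follows that $\operatorname{Re}\Theta=h$. The entire function $\Theta^2=-4\det V$ has real part at most $h^2\le C(1+|\lambda|)^{2n+2}$. It is therefore a polynomial of degree at most $2n+2$. It is not constant, because $h$ vanishes over the axis but not identically.

On the imaginary axis $V$ is anti-Hermitian, so $\|V\|=|\Theta|/2$. For $x>0$ one has $\|V\|^2\le|\Theta|^2e^\Lambda$. For large $C$, the subharmonic function
$$\log^+\frac{\|V\|^2}{C|1+\lambda|^{2n+2}}$$
thus vanishes on the axis and is at most $\Lambda$. By (2-7) it is zero. Hence $V=\sum_{j\le p}V_j\lambda^j$ is a polynomial, of degree $p\ge1$. The existence of such a $V$ is the condition of finite genus.

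The leading coefficient commutes with $A$, so $V_p=cA$. Here $c$ is continuous and $c^2=-\det V_p$ is independent of $s$, so $c$ is a nonzero constant. The equations $\partial_sV_j=\frac1{2c}[V_p,V_{j-1}]$, with $V_{-1}=0$, form an autonomous polynomial system. Therefore $T$ is real analytic.

A closed stabilizer which is not discrete contains a one-parameter subgroup, and this cannot consist of rotations alone. Since $\mu$-almost no $T$ is differentiable, the last assertion follows. ∎

## §4. Discussion

Formula (3-54) of [1] combines three assertions: the ensemble splits according to the spectral curve, the weight is flat in all the times of the hierarchy, and the sum runs over finite genera. Equation (3-14) and Theorem 4 establish the first two for the actual Gibbs measure, with no quasi-classical approximation. The third must be changed. Curves of finite genus are smooth and have probability zero, and by Theorem 5 a thermal elastica has infinitely many independent times.

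Two further changes are needed at positive temperature. The energy is almost surely infinite, so its conservation is replaced by invariance of the measure. Also, the object attached to a rough curve is the flag $\mathcal H_1\subset\mathcal H_3\subset\cdots$, in which each flow is determined up to lower flows and a change of its unit of time. The Gram–Schmidt rule above is one renormalization prescription. Any other continuous choice of basis adapted to the flag differs from it by a finite triangular change of times.

I have not obtained a closed formula for $Z_m(\beta)$ or for the law $\varpi$ of the spectral curve. The counterterms $c_{nj}$ are determined by $\Delta$, but I have not computed their asymptotics as the mollification is removed. The convergence in Theorem 3 is that of the tangent, and nothing is claimed about convergence of the curvature. Whether the hierarchy acts ergodically on $\mu_\Delta$ is not decided here.

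## References

[1] S. Matsutani, *Statistical mechanics of elastica on plane as a model of supercoiled DNA: origin of the MKdV hierarchy*, arXiv:solv-int/9707003.

[2] R. E. Goldstein and D. M. Petrich, Phys. Rev. Lett. **67** (1991) 3203.

[3] N. Saitô, K. Takahashi and Y. Yunoki, J. Phys. Soc. Japan **22** (1967) 219.

[4] S. Matsutani and E. Previato, *From Euler's elastica to the mKdV hierarchy, through the Faber polynomials*, arXiv:1511.08658.

[5] S. Matsutani, *Statistical mechanics of elastica for the shape of supercoiled DNA: hyperelliptic elastica of genus three*, arXiv:2402.04260.

[6] J. Bourgain, Comm. Math. Phys. **166** (1994) 1.

[7] A. Chapouto and J. Forlano, *A continuum of invariant measures for the periodic KdV and mKdV equations*, arXiv:2305.14565.

[8] J. Quastel and B. Valkó, *KdV preserves white noise*, arXiv:math/0611152.

[9] T. Oh, J. Quastel and B. Valkó, *Interpolation of Gibbs measures with white noise for Hamiltonian PDE*, arXiv:1005.3957.

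[10] A. Deya, *Cubic NLS on the circle with white-noise initial data: a strong solution*, arXiv:2612.12903.

[11] T. Kappeler and P. Topalov, Comm. Partial Differential Equations **30** (2005) 435.

[12] T. Kappeler and J.-C. Molnar, SIAM J. Math. Anal. **49** (2017) 2191.

[13] B. Harrop-Griffiths, R. Killip and M. Vişan, *Sharp well-posedness for the cubic NLS and mKdV in $H^s(\mathbb R)$*, Forum Math. Pi **12** (2024).

[14] A. Grünrock, *On the hierarchies of higher order mKdV and KdV equations*, arXiv:0909.2971.

[15] F. Klaus, H. Koch and B. Liu, *Well-posedness for the KdV hierarchy*, preprint (2023).

[16] R. Killip and M. Vişan, Ann. of Math. **190** (2019) 249.

[17] A. G. Reyman and M. A. Semenov-Tian-Shansky, Invent. Math. **54** (1979) 81; **63** (1981) 423.

[18] M. U. Schmidt, *Integrable systems and Riemann surfaces of infinite genus*, arXiv:solv-int/9412006.

[19] B. Eichinger, T. VandenBoom and P. Yuditskii, *KdV hierarchy via Abelian coverings and operator identities*, arXiv:1802.00052.

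[20] M. Avellaneda and F.-H. Lin, C. R. Acad. Sci. Paris Sér. I **309** (1989) 245.

[21] B. Hambly and T. Lyons, Ann. of Math. **171** (2010) 109.

[22] H. Boedihardjo and X. Geng, *$SL_2(\mathbb R)$-developments and signature asymptotics for planar paths with bounded variation*, arXiv:2009.13082.

[23] R. L. Jerrard and D. Smets, Ann. Sci. Éc. Norm. Supér. **45** (2012) 637.

[24] L. D. Faddeev and L. A. Takhtajan, *Hamiltonian Methods in the Theory of Solitons*, Springer, 1987.

[25] T. Ransford, *Potential Theory in the Complex Plane*, Cambridge University Press, 1995.

[26] L. Hörmander, Acta Math. **119** (1967) 147.

[27] G. Ben Arous and R. Léandre, Probab. Theory Related Fields **90** (1991) 377; S. Aida, S. Kusuoka and D. Stroock, *On the support of Wiener functionals*, Pitman Res. Notes Math. Ser. **284** (1993) 3.
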